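\documentclass[a4paper,12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CR}{\mathcal R}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\IP}{IP}
\DeclareMathOperator{\vol}{vol}

\title{Oriented bordism and nontrivial invertible phases of spin systems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider invertible states of quantum spin systems on $\ZZ^d$ when no symmetry is imposed. The cobordism conjecture predicts that the phases of finite order form the group $\Hom(\Tors\Omega^{SO}_{d+1},U(1))$. We prove that in every dimension this group embeds into the group of invertible lattice phases, taken modulo ancillas and automorphisms generated by rapidly decaying interactions. In particular, the four-dimensional $w_2w_3$ phase is nontrivial. The proof uses reflections to carry a hypothetical trivialization from flat space to closed manifolds. This is made possible by a result of independent interest: a random sequence of local resets typically produces an approximately Markov state.
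\end{abstract}

\section{Introduction}

Invertible phases, introduced by Kitaev \cite{Kitaev}, are the gapped phases which can be cancelled by stacking with another system. Kapustin and Sopenko \cite{KS} formulated this notion in terms of infinite-volume states and locally generated automorphisms. They proved that the Hall conductance of a two-dimensional invertible state is a quantized invariant. The Hall conductance requires a conserved charge, and a more basic question is which invertible phases stay distinct when there is no symmetry at all.

Field theory suggests an answer. According to Kapustin \cite{Kapustin} and Freed and Hopkins \cite{FH}, bosonic invertible phases in $d$ spatial dimensions should be classified by
\begin{equation}\label{conj}
\Hom(\Tors\Omega^{SO}_{d+1},U(1))\oplus\Hom(\Omega^{SO}_{d+2},\ZZ),
\end{equation}
where $\Omega^{SO}_*$ is the oriented bordism ring. The second summand describes chiral phases and vanishes unless $d\equiv2 \pmod 4$. For $d=1$ the prediction is a theorem \cite{KSY}. For $d=2$ nontrivial chiral phases are known to exist \cite{Sop1,Sop2,JST}. The first summand consists of Stiefel--Whitney numbers. These are defined on closed curved spacetimes, while a lattice state lives in flat space, so it is far from clear that a state can detect them.

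The first case is the number $w_2w_3$ in $d=4$, which is the anomaly of all-fermion electrodynamics \cite{WPS,KMS}. Exactly solvable models were constructed by Fidkowski, Haah and Hastings \cite{FHH1} and by Chen and Hsin \cite{CH}. The case of general Stiefel--Whitney numbers and the associated quantum cellular automata are studied in \cite{CH,FHH2,Sun}. The argument for nontriviality in \cite{FHH1} assumes that three-dimensional fermionic invertible phases are trivial, which is itself a case of the cobordism conjecture. Certain three-dimensional automata have recently been proved nontrivial \cite{Yang,KLH}, but a nontrivial automaton can prepare a trivial state. Indeed, the three-fermion Walker--Wang state has a quasi-local preparation \cite{quasi}. To our knowledge, no nonzero element of the first summand of (\ref{conj}) has been proved to give a nontrivial lattice phase.

We prove this for all of them. Let $\IP_d$ be the group of invertible phases of spin systems on $\ZZ^d$, as defined in Section \ref{sec:basic}.

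\begin{theorem}\label{main}
To every Stiefel--Whitney number $P$ of $(d+1)$-manifolds one can associate a translation-invariant pure state $\psi_P$ on $\ZZ^d$ such that $\psi_P\otimes\psi_P$ is prepared by a finite-depth circuit. If a stack $\psi_{P_1}\otimes\dots\otimes\psi_{P_s}$ is in the trivial phase, then $P_1+\dots+P_s$ vanishes on $\Tors\Omega^{SO}_{d+1}$. Consequently, for every $d$ there is an injective homomorphism
\[
\Hom(\Tors\Omega^{SO}_{d+1},U(1))\longrightarrow\IP_d .
\]
In particular, $\psi_{w_2w_3}$ represents an element of order two in $\IP_4$.
\end{theorem}

The group on the left is nonzero for $d=4,8,9,10$ and for all $d\ge12$ \cite{Wall}. The theorem excludes preparation by any finite-time evolution with superpolynomially decaying interactions, using ancillas and without translation invariance. It does not assert that the list (\ref{conj}) is complete.

The idea of the proof is as follows. If $\rho$ is the density matrix of a region, its canonical purification $\sqrt\rho$ is a state on the double of the region. By doubling repeatedly and taking a quotient, one can put $\psi_P$ on manifolds with nonzero Stiefel--Whitney classes. We would like to do the same with a circuit that prepares $\psi_P$. The difficulty is that the square root is not a local operation. It acts locally on approximately Markov states \cite{HSWZ}, but the marginals which occur along a circuit need not be Markov. We therefore replace the given path of marginals by another one, produced by resetting large blocks in a random order. A discrete conservation law forces the conditional mutual information to be small along the new path. In two dimensions, reflection positivity was used to construct invariants by Sopenko \cite{Sop2}.

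Section 2 fixes the terminology. In Section 3 we construct the states $\psi_P$ and compute their marginals and partial reflections. Section 4 contains the results on random resets. In Section 5 we prove Theorem \ref{main}. Three technical lemmas are proved in Appendix A. Appendix B shows that the manifolds we use generate the torsion of $\Omega^{SO}_*$.

\section{Preliminaries}

\subsection{Basic definitions}\label{sec:basic}

We identify the sites of $\ZZ^d$ with the unit cubes $q=\prod_j[q_j,q_j+1]$ and measure distances in the maximum norm. Each cube carries a finite-dimensional Hilbert space $\CH_q$, whose dimension may grow polynomially with $|q|$.

Following \cite{KS}, a \emph{0-chain} is a formal sum $\sum_qF_q$ of uniformly bounded self-adjoint observables with the following property: there is a function $f(r)=O(r^{-\infty})$ such that each $F_q$ is within $f(r)$ in norm of an observable supported in the ball of radius $r$ around $q$. An automorphism is \emph{locally generated} if it is the unit-time evolution by a time-dependent 0-chain, with bounds uniform in time.

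Two pure states are in the same \emph{phase} if, after stacking each with a factorized pure state of ancillas, they are related by a locally generated automorphism. Factorized states form the trivial phase. A state $\psi$ is \emph{invertible} if $\psi\otimes\psi'$ is in the trivial phase for some $\psi'$. Invertible phases form an abelian group $\IP_d$ under stacking.

We fix in each $\CH_q$ an orthonormal basis containing a vector $|0\rangle$. Ancillas are in the state $|0\rangle$, and we use the same symbol for any tensor product of these vectors. The basis identifies an operator on $\CH$, with its Hilbert--Schmidt norm, with a vector in $\CH\otimes\CH$. We call the two factors the ket copy and the bra copy.

\subsection{Short circuits}

We will work in boxes of side $O(L)$ and let $L\to\infty$. A length is \emph{short} if it is $L^{o(1)}$. A quantity is \emph{negligible} if it is $O(L^{-\infty})$. Both notions are understood uniformly in all other parameters. We write $\approx$ for equality up to a negligible error, in norm for vectors and in trace norm for density matrices. A sum of polynomially many negligible errors is negligible. All entropies are bounded by a polynomial in $L$. If $\rho\approx\rho'$, then their entropies differ negligibly, and $\sqrt\rho\approx\sqrt{\rho'}$ by the Powers--St\o rmer inequality.

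A \emph{circuit} is a sequence of polynomially many gates, which may be unitaries or channels. Consider the time-ordered subsequences in which consecutive gates have overlapping supports. The \emph{range} of the circuit is the largest diameter of the union of the supports in such a subsequence. A circuit is \emph{short} if its range is short.

A channel \emph{forgets} a set of sites $X$ if its adjoint maps every observable to one supported outside $X$. Equivalently, it factors through the partial trace over $X$.

\subsection{Mirrors}\label{sec:mirrors}

Let $I$ be a fixed finite set, whose elements we call \emph{mirrors}. Each mirror $i$ comes with a subset $O_i\subset\RR^d$. Let $\Gamma=\ZZ_2^I$, with generators $e_i$, and for $S\subset I$ let $\Gamma_S$ be the subgroup generated by the $e_i$ with $i\in S$. An element of $\Gamma$ is even or odd according to the number of generators in it.

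Consider a system with sites $(q,\gamma)$, $\gamma\in\Gamma$, each carrying a copy of $\CH_q$. We call $\gamma$ the \emph{sheet}. Distances are measured after projection to $\RR^d$, and a set of cubes also denotes the set of all sites over it. Even elements of $\Gamma$ act by permuting the sheets. Odd elements act by permuting the sheets and complex conjugating.

A gate over a set of cubes $D$ is \emph{$S$-split} if it is a tensor product of $\Gamma$-translates of one $\Gamma_S$-invariant gate on $D\times\Gamma_S$, with one factor for each coset of $\Gamma_S$. It is then $S'$-split for every $S'\supset S$. A short circuit is \emph{admissible} if each gate is $S$-split for some $S$ such that all the $O_i$, $i\in S$, are within a short distance of the gate. Thus an admissible circuit is $\Gamma$-equivariant and couples the sheets only near the mirrors.

Suppose that an admissible circuit is applied to $|0\rangle$, and let $D$ have short diameter. The marginal of the output on $D$ depends only on the gates within a short distance of $D$. It is therefore a tensor product over the cosets of some $\Gamma_S$, where all the $O_i$, $i\in S$, are within a short distance of $D$.

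\section{Stiefel--Whitney states}

\subsection{Closed manifolds}

All cochains have coefficients in $\ZZ_2$ and are normalized. Recall that the Wu classes of a closed manifold are defined by $\int v_i\,c=\int\Sq^ic$. Any Stiefel--Whitney number of $(d+1)$-manifolds can be written as $P[N]=\int_NP(v_1,\dots,v_d)$ for a homogeneous polynomial $P$, which we fix.

A \emph{field} on a simplicial set is a tuple of cocycles $a=(b_i,c_i)_{1\le i\le d}$, where $b_i$ has degree $i$ and $c_i$ has degree $d+1-i$. This is the same as a simplicial map to the standard model of $\prod_iK(\ZZ_2,i)\times K(\ZZ_2,d+1-i)$. On this space we fix a cocycle $\omega$ representing
\begin{equation}\label{action}
\sum_i\left(b_ic_i+\Sq^ic_i\right)+P(b_1,\dots,b_d),
\end{equation}
and we write $\omega(a)$ for its pullback by $a$. The use of such auxiliary gauge fields to represent characteristic classes is taken from \cite{CH,FHH1}. On a closed $(d+1)$-manifold $N$, the sum over $c_i$ imposes $[b_i]=v_i(N)$. Hence
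\begin{equation}\label{statesum}
\sum_a(-1)^{\int_N\omega(a)}=(-1)^{P[N]}\times(\text{a positive number}).
\end{equation}

We triangulate each cube as a product of simplicial intervals, and let $\CH_q$ have an orthonormal basis labelled by the fields on $q$. The vector $|0\rangle$ is the zero field. By a \emph{complex} we mean a closed topological $d$-manifold $M$ obtained from finitely many copies of lattice cubes by identifying faces that lie over the same face in $\RR^d$. It inherits the structure of a simplicial set. Its Hilbert space is $\bigotimes_{q\subset M}\CH_q$.

Let $\lambda$ be a tuple of cochains on $M$, of degrees one less than those of a field. Let $\hat\lambda$ be the tuple on $M\times[0,1]$ which equals $\lambda$ on $M\times\{1\}$ and vanishes on all other simplices. Define a real orthogonal operator $G_\lambda=\bigotimes_qG_{\lambda,q}$ by
\[
G_{\lambda,q}|a\rangle=(-1)^{\int_{q\times[0,1]}\omega(\mathrm{pr}^*a+\delta\hat\lambda)}\,|a+\delta\lambda\rangle .
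\]
If $\lambda$ vanishes on $q$, then $G_{\lambda,q}=1$, because $\omega(a)=0$ on a $d$-dimensional simplicial set.

The \emph{constraints} of $M$ are the following operators:
\begin{itemize}
\item for each pair of intersecting cubes, the projector onto the configurations which match on the intersection;
\item the operator $G_\lambda$, for each $\lambda$ with a single nonzero entry on a single simplex.
\end{itemize}
A vector \emph{satisfies} a constraint if it is fixed by it. Every constraint is supported on cubes with a common point.

\begin{lemma}\label{unique}
The vectors satisfying all constraints of $M$ form a line, spanned by a real unit vector $\Psi_M$. If $M$ has polynomially many cubes and a unit vector satisfies every constraint up to a negligible error, then it is $\approx\Psi_M$ up to a phase.
\end{lemma}

\begin{proof}
The matching projectors commute with each other and with all $G_\lambda$. Their common range has a basis labelled by the fields on $M$.

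Suppose that $\lambda=\lambda_1+\dots+\lambda_k$ is closed. Joining the $k$ cylinders into $M\times S^1$ gives a field in the class $[a]+t[\lambda]$, where $t$ generates $H^1(S^1)$. Therefore
\begin{equation}\label{loop}
G_{\lambda_k}\cdots G_{\lambda_1}|a\rangle=(-1)^{\int_{M\times S^1}\omega([a]+t[\lambda])}|a\rangle .
\end{equation}
For $\lambda=0$ the sign is $+1$. So on the matching subspace $\lambda\mapsto G_\lambda$ is a representation of an abelian group of exponent two, by signed permutations. Its orbits are the cohomology classes of fields. An orbit carries one invariant vector if the sign in (\ref{loop}) is $+1$ for all closed $\lambda$, and carries none otherwise.

For $\lambda=(\beta_i,\chi_i)$ the exponent in (\ref{loop}) equals
\[
\sum_i\int_M\Big(\big(b_i+v_i(M)\big)\chi_i+\big(c_i+\p_iP(b)\big)\beta_i\Big).
\]
By Poincar\'e duality it vanishes identically for exactly one class, given by $[b_i]=v_i(M)$ and $[c_i]=\p_iP(v(M))$.

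For the last statement, first apply all the matching projectors and then all the projectors $(1+G_\lambda)/2$, which commute on the matching subspace. The vector changes negligibly.
\end{proof}

\begin{remark}\label{stack}
A stack of such models is a model of the same kind, with independent sets of fields and with $\omega$ replaced by a sum. Everything below holds for stacks, with $P[N]$ replaced by $P_1[N]+\dots+P_s[N]$. Ancillas can be included by adding the projectors onto their state $|0\rangle$ to the constraints.
\end{remark}

\subsection{Marginals}

Let $R$ be a union of cubes of $M$. Its \emph{frontier} consists of the simplices of $R$ which also belong to a cube not in $R$. The double $DR$ is made of two copies of $R$ glued along the frontier. We call $R$ \emph{regular} if $DR$ is a closed manifold.

An operator $\xi$ on $\CH_R$ is a vector in the Hilbert space of $DR$. It satisfies the constraints of $DR$ if and only if both of the following hold:
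\begin{itemize}
\item[(i)] $E\xi=\xi E^*=\xi$ for every matching projector $E$ between cubes of $R$, and for every $E=G_\lambda$ with $\lambda$ on a simplex of $R$ outside the frontier;
\item[(ii)] $\xi$ commutes with the values of the field on frontier simplices, and with $\bigotimes_{q\subset R}G_{\lambda,q}$ for $\lambda$ on a frontier simplex.
\end{itemize}

\begin{lemma}\label{marg}
Let $R$ be regular and let $\rho_R$ be the marginal of $\Psi_M$. Then $\rho_R$ is proportional to a projector $\Pi_R$, and $\sqrt{\rho_R}=\pm\Psi_{DR}$.

Let $X$ be a union of cubes not in $R$, and let $B\subset R$ contain all cubes of $R$ that meet $X$. If $B$, $B\cup X$ and $R\cup X$ are regular as well, then
\begin{equation}\label{markov}
\Pi_{B\cup X}\Pi_R=\Pi_{R\cup X},\qquad \Tr_X\Pi_{B\cup X}=c^{-1}\Pi_B\quad\text{for some }c>0 .
\end{equation}
\end{lemma}

\begin{proof}
Property (i) is clear for $\rho_R$. Property (ii) holds because the frontier values are recorded in cubes outside $R$, and because $G_\lambda$ is a product over cubes. Both properties pass to $\rho_R^2$. By Lemma \ref{unique}, $\rho_R$ and $\rho_R^2$ are both proportional to $\Psi_{DR}$. This proves the first assertion and the trace formula.

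By (i) and (ii), $\Pi_R$ and $\Pi_{B\cup X}$ commute with every constraint of $M$. A constraint supported in $R\cup X$ is supported in $R$ or in $B\cup X$, and is then absorbed by the corresponding projector. So the product $\Pi_{B\cup X}\Pi_R$ satisfies (i) for the region $R\cup X$. It satisfies (ii) because each factor does. Hence it is a multiple of $\Pi_{R\cup X}$. Both factors act as the identity on the range of $\Pi_{R\cup X}$, so the multiple is one.
\end{proof}

By (\ref{markov}), a channel $\CH_B\to\CH_{B\cup X}$ which takes $\rho_R$ to $\rho_{R\cup X}$ is given by
\begin{equation}\label{grow}
\xi\mapsto c\,\Pi_{B\cup X}(\xi\otimes1_X)\Pi_{B\cup X}+(1-\Pi_B)\xi(1-\Pi_B)\otimes|0\rangle\langle0|_X .
\end{equation}

We next describe a supply of regular regions. Write $q\preceq q'$ if for each $j$ either $q_j=q'_j$, or $q_j$ is even and $q_j'=q_j\pm1$. A \emph{filter} is a finite set of cubes that is closed upwards in this order. Intersections of filters are filters. An \emph{odd box}, meaning a box whose extreme cubes have odd indices in each direction, is a filter.

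Let $Q$ be an odd box, and assign each of its facets to a mirror. Define
\[
M(Q)=(Q\times\Gamma)/\sim,\qquad (p,\gamma)\sim(p,\gamma+e_i)\ \text{ if $p$ lies in a facet assigned to }i .
\]
This is the usual reflection construction \cite{DJ}.

\begin{lemma}\label{regular}
$M(Q)$ is a complex, and the preimage in $M(Q)$ of any filter $R\subset Q$ is regular.
\end{lemma}

\begin{proof}
The statement is local, and it suffices to examine a neighborhood of each lattice vertex. Center the coordinates there, with the odd cube on the positive side in each direction. Then $Q$ looks like $[0,\infty)^k\times\RR^{d-k}$, and $R$ looks like $[0,\infty)^k\times R'$, where $R'$ is an upward closed union of orthants.

If $R'$ is neither empty nor everything, it is the region above the graph of a Lipschitz function on the hyperplane orthogonal to $(1,\dots,1)$. It is then homeomorphic to a half-space, and its double is $\RR^{d-k}$. The first $k$ coordinates fall into groups according to their mirrors. Each group gives an orthant, which is doubled along its whole boundary and so becomes a Euclidean space.
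\end{proof}

\subsection{The state in infinite volume}\label{sec:infinite}

Given an odd box $R$, place it in the interior of one sheet of a larger $M(Q)$. By Lemma \ref{marg} the marginal $\rho_R$ does not depend on $Q$. These marginals are consistent and define a state $\psi_P$ on $\ZZ^d$. Every box is regular, so its marginal is also given by Lemma \ref{marg}. Hence $\psi_P$ is translation invariant.

One can pass from a filter to a larger one by adding cubes one at a time. We do this in $6^d$ rounds, one for each residue of the index modulo $6$, in a fixed order of decreasing number of odd coordinates. All intermediate sets are then filters. When $q$ is added to $R$, we take $B$ to be the intersection of $R$ with the smallest odd box containing all cubes that meet $q$. This box has side at most $5$, so the steps within one round have disjoint supports. The sets $B$ and $B\cup q$ are filters, and (\ref{markov}) applies. We call this the \emph{growth procedure}.

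The map $\xi\mapsto\sqrt c\,\Pi_{B\cup q}(\xi\otimes1_q)$ takes $\sqrt{\rho_R}$ to $\sqrt{\rho_{R\cup q}}$, and it is isometric on operators with $\Pi_B\xi=\xi$. It is therefore implemented by a unitary on the two copies of $B\cup q$, with both copies of $q$ initially in the state $|0\rangle$.

Growing an odd box $R$ from the empty set thus prepares $\Psi_{DR}$ by a circuit of depth $6^d$. Away from the boundary the gates do not depend on $R$, and by Lemma \ref{marg} the state there is $\psi_P\otimes\psi_P$. So a finite-depth circuit prepares $\psi_P\otimes\psi_P$. In particular $\psi_P$ is pure and invertible, and its class in $\IP_d$ has order at most two.

\begin{remark}
Let $E_q$ be the image of $1-|0\rangle\langle0|_q$ under this circuit. Then $\sum_q(\mathrm{id}\otimes\psi_P)(E_q)$ is a finite-range Hamiltonian with nonnegative terms. Its only zero-energy state is $\psi_P$, and its gap is at least $1$. Thus $\psi_P$ is a gapped ground state in the sense of \cite{KS}.
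\end{remark}

\subsection{Partial reflection}\label{sec:partial}

Consider a product of spheres of positive dimensions $m_1,\dots,m_p$ with $\sum m_j=d-1$. A \emph{sign change} reverses some of the Cartesian coordinates on the spheres. It is even or odd according to their number. Let $H$ be a group of even sign changes acting freely, and let $\iota$ be an odd sign change. Put
\begin{equation}\label{test}
F=(S^{m_1}\times\dots\times S^{m_p})/H,\qquad N=(S^2\times F)/(-1,\iota).
\end{equation}
We call the oriented $(d+1)$-manifold $N$ a \emph{test manifold}.

Let $Q=[1,2L]^d$. Divide the coordinates into groups of sizes $m_1,\dots,m_p,1$, the last group consisting of $x_d$. Assign each lower facet $\{x_j=1\}$ to its own mirror. For each group, assign all its upper facets $\{x_j=2L\}$ to one further mirror. The cube of a group of size $m$ is homeomorphic to the positive orthant of $S^m$, with its $m+1$ mirrors corresponding to the coordinate hyperplanes. Hence $M(Q)=S^{m_1}\times\dots\times S^{m_p}\times S^1$, and $\Gamma$ acts by sign changes.

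The quotient $M=M(Q)/H$ is a complex, equal to $F\times S^1$ as a simplicial set. Let $g\in\Gamma$ be the product of $\iota$ with the generator for the facet $\{x_d=1\}$. It is even, and it acts on $M$ by $\iota$ times a reflection of the circle.

Let $R$ be one of the two components of $\{x_d\le L\}$ in $M$. It is $g$-invariant, and its boundary consists of two copies of $F$, which $g$ exchanges. Let $g_R$ be the unitary that permutes the cubes of $R$ by $g$ and fixes the others. Finally, let $B$ be the set of cubes within $\lfloor L/2\rfloor$ steps along the circle from one component of $\p R$. Then $B$ and $gB$ are disjoint.

Partial reflections are a familiar way to extract partition functions on $\RP^2$ \cite{PT,SSR}. We need a version which tolerates arbitrary operations near the cuts.

\begin{lemma}\label{sign}
Let $W_1$ be a unitary on the cubes of $B$ that do not meet the frontier of $B$, and let $W=W_1\cdot gW_1g$. Then $\langle W\Psi_M|g_R|W\Psi_M\rangle$ is a positive multiple of $(-1)^{P[N]}$.
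\end{lemma}

\begin{proof}
First let $W=1$. Let $D^2$ be the cone over the circle. For a field $a$ on $M$, let $Z(a)$ be the sum of $(-1)^{\int\omega}$ over all extensions of $a$ to $F\times D^2$. Extend $\lambda$ to $F\times D^2$ and apply the Stokes formula on $F\times D^2\times[0,1]$. This shows that the vector $Z=\sum_aZ(a)|a\rangle$ is fixed by $G_\lambda$, so it is a multiple of $\Psi_M$.

The number $\langle Z|g_R|Z\rangle$ is the state sum on two copies of $F\times D^2$, glued by $g$ along $R$ and by the identity along the rest of the boundary. The two disks form $\RP^2$, and the monodromy of the fiber is $\iota$. So the glued space is $N$. By (\ref{statesum}), $Z\ne0$ and the lemma holds for $W=1$.

In general, identify $gB$ with $B$ by means of $g$. Write $g_R=g_{R_0}\Sigma$, where $R_0=R\setminus(B\cup gB)$ and $\Sigma$ swaps the two copies of $B\cap R$. Then
\[
\langle W\Psi_M|g_R|W\Psi_M\rangle=\langle\Psi_M|g_{R_0}\Xi_W|\Psi_M\rangle,\qquad
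\Xi_W=(\Pi_B\otimes\Pi_B)\,W^*\Sigma W\,(\Pi_B\otimes\Pi_B).
\]
Regard $\Xi_W$ as a vector on four copies of $B$. It has property (i) because of the projectors. At the end of $B$ lying outside $R$, it commutes with the frontier operators of (ii) in each copy. At the end lying inside $R$, it intertwines the frontier operators of one copy with those of the other.

These are the constraints of the complex made by joining four copies of $B$ into a ring $F\times S^1$. By Lemma \ref{unique}, all the $\Xi_W$ lie on one line. Moreover
\[
\Tr\Xi_W=\Tr\Big[\big(\Tr_{B\setminus R}W_1\Pi_BW_1^*\big)^2\Big]>0 .
\]
So $\Xi_W$ is a positive multiple of $\Xi_1$.
\end{proof}

\section{Random resets}

\subsection{Setting}

This section does not use the particular form of the states. Consider a box of side $O(L)$, with sheets labelled by $\Gamma$ as in Section \ref{sec:mirrors}. Let $r_0\ge1$ and $\ell\ge r_0\log^3L$ be short integers. For $x\in\ZZ^d$, let $C_x(t)$ be the set of cubes $q$ of the box with $|q-\ell x|\le t\ell$. Let $\Lambda$ be the set of those $x$ for which $C_x(1)$ is nonempty.

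A \emph{reset at $x$} is an admissible circuit of channels which has range at most $r_0$, is supported in $C_x(3)$, and forgets $C_x(2)$.

\begin{theorem}\label{wall}
Let $\sigma$ be a density matrix, and suppose that for each $x\in\Lambda$ there is a reset $\CR_x$ with $\CR_x(\sigma)=\sigma$. Let $O\subset\RR^d$, and suppose that the marginal of $\sigma$ outside some short neighborhood of $O$ is $\approx|0\rangle\langle0|$. Regard the ket and bra copies as the two sheets of a new mirror with set $O$. Then $\sqrt\sigma\approx U|0\rangle$ for a unitary circuit $U$ which is admissible for $\Gamma\times\ZZ_2$.
\end{theorem}

Note that the generator of the new $\ZZ_2$ acts on operators by $\xi\mapsto\xi^*$.

Put $\CR^1_x=\CR_x$, and let $\CR_x^0$ replace every site of $C_x(2)$ by $|0\rangle$. Let $T=\log^2L$ and fix $s\in[0,1]$. Take a Poisson process of unit intensity on $\Lambda\times[0,T]$. We call the two coordinates of a point its \emph{position} and its \emph{age}. Each point independently receives type $1$ with probability $s$ and type $0$ otherwise. Apply the corresponding resets to $|0\rangle$, the oldest first.

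Resets at $x$ and $y$ commute if $|x-y|>6$. Order the points by the transitive closure of the following relation: $i<j$ if $i$ is younger than $j$ and their positions are at distance at most $6$. The output depends only on this partially ordered set, labelled by positions and types. It is a \emph{heap} in the sense of \cite{Viennot}. We denote the heap by $h$, its law by $\mu$, the composite channel by $\CR_h$, and the output by $\rho_h$.

The expected number of sequences of $k$ points with increasing ages and consecutive distances at most $6$ is at most $|\Lambda|(13^dT)^k/k!$. Let $K=C_0T$ with $C_0$ a large constant. Call a heap \emph{good} if its chains have at most $K$ points and every $x\in\Lambda$ occurs in it as a position. The probability that $h$ is not good is negligible. With $C_0$ large enough, this remains true after adding up to $21^d$ points in any way.

In the Heisenberg picture, the support of an observable advances by at most $r_0$ at each reset, and successive advances take place along a chain. If all chains have at most $K$ points, the total advance is at most $Kr_0\le\ell/2$ for large $L$. For such heaps we obtain two facts.
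\begin{itemize}
\item[(H1)] If $h$ has a point at position $x$, then $\CR_h$ forgets $C_x(1)$. In particular, for good $h$ the output of $\CR_h$ does not depend on the input.
\item[(H2)] Suppose that we change the type of a point at $x$, or exchange it with an adjacent point in the order. Then the marginal of $\rho_h$ outside $C_x(10)$ does not change.
\end{itemize}

\subsection{The Markov property}

We write $I(X:C)$ and $I(X:C|B)$ for the mutual information and the conditional mutual information. For steady states, rapid mixing implies decay of the latter when the generator is frustration-free \cite{RSCA}, but not in general \cite{NZH}. The mixture of $\CR^0$ and $\CR^1$ is frustrated. The next lemma concerns the state \emph{conditioned on the history} $h$, and for this state no frustration-freeness is needed.

\begin{lemma}\label{key}
There is an integer $m$, bounded by a power of $\log L$, with the following property. For $o\in\Lambda$ put $X=C_o(10)$ and $Y=C_o(m+20)$. Then $\EE\,I(X:Y^c|Y\setminus X)_{\rho_h}$ is negligible, uniformly in $o$ and $s$.
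\end{lemma}

\begin{proof}
The letter $\kappa$ denotes quantities bounded by a power of $\log L$ and independent of $m$. Let $\Phi(h)=I(Y:Y^c)_{\rho_h}$. Let $xh$ be the heap obtained by adding a youngest point at $x$, of random type. For $x\in\Lambda$ with $|x-o|\le m$ define
\[
\delta_x=\EE\big[\Phi(h)-\Phi(xh)\big],\qquad
\gamma_x(h)=I\big(C_x(10):Y^c\,\big|\,Y\setminus C_x(10)\big)_{\rho_h}.
\]
The added reset acts inside $Y$. So $\Phi(h)-\Phi(xh)\ge0$ for every $h$, by monotonicity of the mutual information. We also have $\gamma_x(h)\ge0$ and
\begin{equation}\label{chain}
\Phi(h)-\gamma_x(h)=I\big(Y\setminus C_x(10):Y^c\big)_{\rho_h}.
\end{equation}
All these quantities are bounded by a polynomial in $L$, so heaps which are not good contribute negligibly.

\medskip\noindent
\emph{Step 1: comparison of measures.}
Let $\mathcal P_h\subset[0,T]^h$ be the polytope of age assignments compatible with the order. Then $\mu(h)=e^{-|\Lambda|T}\,\pi(h)\vol\mathcal P_h$, where $\pi(h)$ is the product of the probabilities of the types.

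The law of $xh$ is given by the same formula, with $\mathcal P_h$ replaced by the facet on which a minimal point at $x$ has age zero. Next let $0<|x-y|\le6$. Insert two points of random types at $x$ and $y$, with the same age $t$, regarding the one at $x$ as younger. Let $\mu_{xy}$ be the law of the resulting heap, integrated over $t\in[0,T]$. It is given by the same formula, with $\mathcal P_h$ replaced by the facets on which a point at $x$ has the same age as a point at $y$ covering it.

For a good heap there are at most $K$ such facets, and each point has at most $K(12K+1)^d$ points above it or below it. By Lemma \ref{polytope}, both the law of $xh$ and the measure $\mu_{xy}$ are at most $\kappa\mu$ on good heaps.

\medskip\noindent
\emph{Step 2: $\delta$ controls $\gamma$.}
Let $|x-o|\le m-10$. Add youngest points successively at all $z\in\Lambda$ with $|z-x|\le10$. Their composite acts inside $Y$, and by (H1) it forgets $C_x(10)$. By (\ref{chain}) it decreases $\Phi$ by at least $\gamma_x(h)$. There are at most $21^d$ steps. The decrease at each step is nonnegative, and the law of the heap before each step is at most $\kappa\mu$ on good heaps. Therefore
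\begin{equation}\label{step2}
\EE\gamma_x\le\kappa\sum_{|z-x|\le10}\delta_z+O(L^{-\infty}).
\end{equation}

\medskip\noindent
\emph{Step 3: $\delta$ is the divergence of a current.}
Let the age of the added point at $x$ increase from $0$ to $T$. At the start the heap is $xh$. At the end the added point has no effect if $h$ is good, by (H1). In between, $\Phi$ changes only when the added point passes a point of the process at a position $y$ with $0<|y-x|\le6$. The Mecke formula for the Poisson process gives
\begin{equation}\label{div}
\delta_x=\sum_yJ_{xy}+O(L^{-\infty}),\qquad J_{xy}=\int\Phi\,d\mu_{yx}-\int\Phi\,d\mu_{xy}=-J_{yx},
\end{equation}
where $J_{xy}=0$ unless $0<|x-y|\le6$.

By (H2) and (\ref{chain}), $\Phi-\gamma_x$ is unchanged when the two inserted points are exchanged. So we may replace $\Phi$ by $\gamma_x$ in the definition of $J_{xy}$, at a negligible cost. For $|x-o|\le m-10$, Step 1 and (\ref{step2}) now give
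\begin{equation}\label{current}
|J_{xy}|\le\kappa\sum_{|z-x|\le10}\delta_z+O(L^{-\infty}).
\end{equation}

\medskip\noindent
\emph{Step 4: summation by parts.}
Let $0<\eta<1$. Put $f_x=e^{-\eta|x-o|}$ for $|x-o|\le m$, and $f_x=0$ otherwise. By (\ref{div}),
\[
\sum_xf_x\delta_x=\frac12\sum_{x,y}(f_x-f_y)J_{xy}+O(L^{-\infty}).
\]
If $|x-o|\le m-10$, then $|f_x-f_y|\le C\eta f_z$ whenever $|y-x|\le6$ and $|z-x|\le10$, and we can use (\ref{current}). In the remaining terms both $f_x$ and $f_y$ are at most $e^{-\eta(m-16)}$. Thus
\[
\sum_xf_x\delta_x\le\eta\kappa\sum_xf_x\delta_x+L^{O(1)}e^{-\eta m}+O(L^{-\infty}).
\]
Take $\eta=1/(2\kappa)$ and $m=\lceil\eta^{-1}\log^2L\rceil$. Then the left-hand side is negligible. Its terms are nonnegative, so $\delta_z$ is negligible for $|z-o|\le10$. The lemma follows from (\ref{step2}).
\end{proof}

\subsection{From Markov states to circuits}

\begin{proof}[Proof of Theorem \ref{wall}]
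Give each point an independent uniform mark in $[0,1]$, and let it have type $1$ when its mark is less than $s$. As $s$ increases from $0$ to $1$, the types flip one at a time.

Choose a grid in $[0,1]$ whose mesh is a sufficiently high power of $1/L$. With probability tending to one, no two marks lie in the same interval of the grid. Apply Lemma \ref{key}, the Markov inequality, and a union bound over the grid and over $o\in\Lambda$. With probability tending to one, the conditional mutual information in Lemma \ref{key} is then negligible for every $o$ and every state in the sequence.

With probability tending to one, the heap is also good. The same count as for ages bounds by a power of $\log L$ the length of any sequence of points with increasing marks and consecutive distances at most $2m+40$. Fix a realization with all these properties. The first state in the sequence is $|0\rangle\langle0|$. By (H1), the last one is $\CR_h(\sigma)=\sigma$.

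Consider one flip, at position $o$, from $\rho$ to $\rho'$. With $X$ and $Y$ as in Lemma \ref{key}, put $B=Y\setminus X$ and $C=Y^c$. By (H2), $\rho_{BC}=\rho'_{BC}$.

\medskip\noindent
\emph{Flips far from $O$.}
By (H1) we may compute $\rho$ and $\rho'$ using the input $\sigma$. Their marginals on $X$ depend only on the resets within a short distance of $X$. If $X$ lies outside a suitable short neighborhood of $O$, each of these resets fixes $\sigma$ up to a negligible error, whatever its type. Then $\rho_X\approx\rho'_X\approx|0\rangle\langle0|$. Hence $\rho\approx|0\rangle\langle0|_X\otimes\rho_{BC}\approx\rho'$, and no gate is needed.

\medskip\noindent
\emph{Flips near $O$.}
Both states are outputs of admissible circuits. By Section \ref{sec:mirrors}, $\rho_Y$ and $\rho_Y'$ are $\Gamma$-invariant tensor products over the cosets $\alpha$ of some $\Gamma_S$, where $S$ consists of mirrors within a short distance of $Y$. Write $X=\bigcup X_\alpha$ and $B=\bigcup B_\alpha$ accordingly.

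Depolarize each site with probability $e^{-L}$. This changes the states negligibly, preserves all the properties just listed, and makes $\|\log\rho\|$ and $\|\log\rho'\|$ polynomial in $L$. Define isometries
\[
\Theta_\alpha(\xi)=\rho_{X_\alpha B_\alpha}^{1/2}\,\rho_{B_\alpha}^{-1/2}\,(\xi\otimes1_{X_\alpha}),
\]
and let $\xi_0=\sqrt{\rho_{BC}}$. Since $\rho_Y$ is a product,
\[
I\big(X_\alpha:(B\setminus B_\alpha)\cup C\,\big|\,B_\alpha\big)=I(X_\alpha:C|B)\le I(X:C|B).
\]
Lemma \ref{root} therefore gives both
\[
\Theta_\alpha\xi_0\approx\sqrt{\rho_{X_\alpha BC}}\qquad\text{and}\qquad\Big(\prod_\alpha\Theta_\alpha\Big)\xi_0\approx\sqrt\rho .
\]

Let $\tilde\Theta_\alpha(\xi)=\frac12\big(\Theta_\alpha(\xi)+\Theta_\alpha(\xi^*)^*\big)$. This is a linear contraction which commutes with $\Gamma_S\times\ZZ_2$. Since $\xi_0$ and $\sqrt{\rho_{X_\alpha BC}}$ are self-adjoint, $\tilde\Theta_\alpha\xi_0\approx\Theta_\alpha\xi_0$. Maps with different $\alpha$ act on different tensor factors. So we may replace the factors one at a time and obtain $(\prod\tilde\Theta_\alpha)\xi_0\approx\sqrt\rho$. Both vectors have norm one, and hence also $(\prod\tilde\Theta_\alpha)^*\sqrt\rho\approx\xi_0$.

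Define $\tilde\Theta'_\alpha$ from $\rho'$ in the same way, and put $E_\alpha=\tilde\Theta_\alpha'\tilde\Theta_\alpha^*$. These contractions act on the ket and bra copies of $X_\alpha\cup B_\alpha$, they are $\Gamma$-translates of each other, and
\[
\Big(\bigotimes_\alpha E_\alpha\Big)\sqrt\rho\approx\sqrt{\rho'} .
\]

We can write $E_\alpha=u_\alpha|E_\alpha|$ with $u_\alpha$ a unitary commuting with $\Gamma_S\times\ZZ_2$. Indeed, for one coset take a limit point of the unitary parts of $E_\alpha+\epsilon$ as the real number $\epsilon$ tends to zero, and translate it to the other cosets. The positive contraction $\bigotimes|E_\alpha|$ preserves the norm of $\sqrt\rho$ up to a negligible error, so it fixes $\sqrt\rho$ up to a negligible error. Therefore $(\bigotimes u_\alpha)\sqrt\rho\approx\sqrt{\rho'}$.

The gate $\bigotimes u_\alpha$ is supported over $Y$. It is split with respect to $S$ together with the new mirror, and it lies within a short distance of $O$. Apply these gates in the order of the marks. The bound on sequences with increasing marks shows that the resulting circuit is short. It is therefore admissible, and it takes $|0\rangle$ to $\sqrt\sigma$ up to a negligible error.
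\end{proof}

\section{Nontriviality of the phases}

Let $\psi$ be a stack of states $\psi_{P_1},\dots,\psi_{P_s}$, and put $P=P_1+\dots+P_s$. Throughout this section we assume that $\psi$ is in the trivial phase. We include the necessary ancillas in the model, as in Remark \ref{stack}. Fix a test manifold $N$, and let $Q$, $M$, $R$, $B$ and $g$ be as in Section \ref{sec:partial}.

\subsection{Reflecting a circuit}

Number the mirrors of $Q$ from $1$ to $n$. For the mirror of a lower facet let $O_i=\{x_j<1\}$. For the upper mirror of a group, let $O_i$ be the set where $x_j>2L$ for some $j$ in that group. To keep all systems finite, we add a mirror $0$, with $O_0$ the complement of $[1-2L,4L]^d$.

Let $Q_k$ be the complement of $O_0\cup\dots\cup O_k$. It is an odd box. Each of its facets lies in the boundary of exactly one of these sets, and we assign it to that mirror. Let $\Gamma_k=\ZZ_2^{\{0,\dots,k\}}$ and $M_k=M(Q_k)$. Then $M_0$ is the double of $Q_0$. For $k\ge1$, the complex $M_k$ is the double of the preimage of $Q_k$ in $M_{k-1}$.

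\begin{lemma}\label{induct}
For $0\le k\le n$ there is an admissible unitary circuit $U_k$ with $U_k|0\rangle\approx\pm\Psi_{M_k}$.
\end{lemma}

\begin{proof}
For $k=0$ let $\rho$ be the marginal of $\psi$ on $Q_0$. For $k\ge1$ let $\rho$ be the marginal of $\Psi_{M_{k-1}}$ over $Q_k$. By Lemmas \ref{marg} and \ref{regular}, $\sqrt\rho=\pm\Psi_{M_k}$. There is an admissible unitary circuit $U$ such that the marginal of $U|0\rangle$ over $Q_k$ is $\approx\rho$. For $k=0$ this follows from the triviality of $\psi$ and Lemma \ref{lga}. For $k\ge1$ it is the induction hypothesis.

Let $r_1$ be the range of $U$. Let $V$ consist of those gates of $U^{-1}$ which lie over $Q_k$ together with all the gates in their causal past. Put $\sigma=V\rho V^*$. The marginal of $\sigma$ on the cubes farther than $2r_1$ from $O_k$ is $\approx|0\rangle\langle0|$.

We now construct resets for $\sigma$. Let $D$ be a box whose extreme cubes have even indices. Removing its cubes from $Q_k$ leaves a filter. Erase all sites over $D$, and restore them by the growth procedure of Section \ref{sec:infinite}.

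At each step of this procedure, the preimage of the support is a disjoint union of translates indexed by the cosets of a subgroup $\Gamma_S\subset\Gamma_{k-1}$. Here $S$ consists of the mirrors whose facets meet the support. The projectors in (\ref{markov}) are real, $\Gamma_{k-1}$-invariant, and factorize over these translates. We apply the channel (\ref{grow}) on each translate separately. The result is an admissible circuit $\CR_D$ of bounded range, which is supported near $D$, forgets $D$, and fixes $\rho$.

The channel $\xi\mapsto V\CR_D(V^*\xi V)V^*$ fixes $\sigma$. The gates of $V$ outside the causal future of the support of $\CR_D$ cancel in this expression. So this channel is an admissible circuit of range $r_0=O(r_1+1)$. It is supported within distance $r_0$ of $D$, and it forgets the cubes at depth more than $r_0$ in $D$. Take $\ell=\lceil r_0\log^3L\rceil$, and choose $D$ of side $5\ell+O(1)$, centered near $\ell x$. We obtain a reset at $x$ which fixes $\sigma$.

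By Theorem \ref{wall} with $O=O_k$, the vector $\sqrt\sigma$ is prepared, up to a negligible error, by a circuit admissible for $\Gamma_k$. The circuit $V\otimes\bar V$ is admissible for $\Gamma_k$ as well, and $\sqrt\rho=(V\otimes\bar V)^{-1}\sqrt\sigma$.
\end{proof}

\subsection{Passing to the quotient}

We have $Q_n=Q$, and $O_0$ is at distance $2L$ from $Q$. So $M_n$ consists of two copies of $M(Q)$, which $U_n$ does not couple. We keep one copy, with its group $\Gamma=\ZZ_2^{\{1,\dots,n\}}$ and an admissible circuit $\tilde U$ that prepares $\Psi_{M(Q)}$ up to a phase and a negligible error.

If all the mirrors in a set $S$ are within a short distance of some cube, then $\Gamma_S$ fixes a point of $M(Q)$. Since $H$ acts freely, $H\cap\Gamma_S=0$. Thus each coset of $\Gamma_S$ maps injectively to the set $\Gamma/H$ of sheets of $M$.

An $S$-split gate therefore defines a gate on $M$, with one factor for each $H$-orbit of cosets. The choice of a coset within the orbit does not matter, because the elements of $H$ are even and act without complex conjugation. Let $U$ be the resulting circuit on $M$.

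The expectation value of a constraint in $U|0\rangle$ involves only the gates within a short distance of it. These are $S$-split for a common set $S$ of the above kind. The computation therefore takes place on a single coset, and it is the same as for a lift of the constraint in $\tilde U|0\rangle$. So $U|0\rangle$ satisfies all constraints of $M$ up to negligible errors. By Lemma \ref{unique},
\begin{equation}\label{prep}
U|0\rangle\approx\Psi_M\quad\text{up to a phase.}
\end{equation}

\subsection{Proof of Theorem \ref{main}}

Regard each factor of each gate of $U$ as a separate gate. The support of such a gate has short diameter in $M$. The element $g$ is even, so it permutes these gates without complex conjugation, and it preserves their causal order.

Let $W^{-1}$ be the product of the gates that act both inside and outside $R$, together with all gates in their causal future. These gates lie within a short distance of the two components of $\p R$, and $g$ exchanges the two groups. Hence $W=W_1\cdot gW_1g$, with $W_1$ as in Lemma \ref{sign}.

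The remaining gates give $WU=U_{\rm in}U_{\rm out}$. Here $U_{\rm in}$ is supported in $R$ and commutes with $g$, and $U_{\rm out}$ is supported outside $R$. Both commute with $g_R$, and $g_R|0\rangle=|0\rangle$. By (\ref{prep}),
\[
\langle W\Psi_M|g_R|W\Psi_M\rangle=1+O(L^{-\infty}).
\]
For large $L$, Lemma \ref{sign} now gives $P[N]=0$.

Thus $P$ vanishes on all test manifolds. By Lemma \ref{generators} it vanishes on $\Tors\Omega^{SO}_{d+1}$. The remaining properties of the states were established in Section \ref{sec:infinite}.

By Wall's theorem \cite{Wall}, $\Tors\Omega^{SO}_{d+1}$ has exponent at most two and its elements are distinguished by Stiefel--Whitney numbers. Choose numbers $P_1,\dots,P_s$ whose restrictions form a basis of its character group, and send $P_j$ to the class of $\psi_{P_j}$. This defines a homomorphism, since each of these classes has order at most two. We have just shown that its kernel is zero. Finally, $\Omega^{SO}_5=\ZZ_2$ is detected by $w_2w_3$. \qed

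\section{Concluding remarks}

We have shown that all the finite-order phases predicted by the cobordism conjecture exist on the lattice and are pairwise distinct. For $d\not\equiv2\pmod4$ this is the whole group (\ref{conj}), and what remains of the conjecture in these dimensions is the assertion that there are no other phases. Our method does not address that assertion, or the summand of infinite order.

The only properties of the cocycle $\omega$ that we used are Lemma \ref{unique} and the sign of the state sum (\ref{statesum}). The proof therefore applies to any action for $\ZZ_2$ gauge fields with these properties. We have not compared our lattice regularization with those of \cite{FHH1,CH}.

The argument is consistent with the known trivialization in three dimensions. A four-dimensional test manifold has the Euler characteristic of the orientable surface $F$, which is even. So $w_2^2$ vanishes on it, and there is no obstruction to a quasi-local preparation of the three-fermion state, in agreement with \cite{quasi}.

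\appendix
\numberwithin{equation}{section}
\section*{Appendices}

\section{Some technical lemmas}

\begin{lemma}\label{lga}
Let $\psi$ be the image of a factorized pure state under a locally generated automorphism, and let $D$ be a box within distance $O(L)$ of the origin. There is a short unitary circuit $U$ on a larger box such that the marginals of $\psi$ and $U|0\rangle$ on $D$ differ negligibly.
\end{lemma}

\begin{proof}
Since $f(r)=O(r^{-\infty})$, there is a short $r$ for which $f(r)$ is negligible. Replace each term of the generator by a self-adjoint approximation of radius $r$, and drop the terms farther than $L$ from $D$. By the Lieb--Robinson bound \cite{LR}, the new evolution keeps observables on $D$ within distance $L/2$ of $D$, up to a negligible error. By the Duhamel formula, the two evolutions then differ negligibly on the unit ball of the algebra of $D$.

Group the sites into blocks of side $r$, and divide the time interval into $O(r^d)$ steps. Each step is an evolution of bounded range and bounded strength on the lattice of blocks. By \cite{HHKL}, such an evolution is approximated to accuracy $\epsilon$ by a circuit of bounded depth whose gates have diameter $O(\log(L/\epsilon))$ blocks. Take $\epsilon=e^{-\log^2L}$. One more layer of on-site gates prepares the factorized state from $|0\rangle$.
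\end{proof}

The next lemma is close to the results of \cite{HSWZ}, which lift locally reversible channels \cite{SH,Sang} to canonical purifications. We include a proof because we need the explicit form of the isometry. The use of complex interpolation follows \cite{JRSWW}.

\begin{lemma}\label{root}
Let $\rho$ be an invertible density matrix on $\CH_X\otimes\CH_B\otimes\CH_C$, and let $\Omega=2+4\|\log\rho\|$. The map $\Theta(\xi)=\rho_{XB}^{1/2}\rho_B^{-1/2}(\xi\otimes1_X)$ is a Hilbert--Schmidt isometry, and
\[
\big\|\sqrt\rho-\Theta\sqrt{\rho_{BC}}\big\|_2^4\le20\,\Omega\,I(X:C|B).
\]
\end{lemma}

\begin{proof}
Taking the trace over $X$ shows that $\xi\mapsto\rho_{XB}^z\rho_B^{-z}(\xi\otimes1_X)$ is isometric whenever $\mathrm{Re}\,z=1/2$. Consider
\[
G(z)=\Tr\big(\rho^{1-z}\rho_{XB}^z\rho_B^{-z}\rho_{BC}^z\big).
\]
This is a finite linear combination of exponentials $e^{\nu z}$ with $\nu$ real and $|\nu|\le\Omega$. We have $|G|\le1$ on the line $\mathrm{Re}\,z=0$ by unitarity, and on the line $\mathrm{Re}\,z=1/2$ by the Cauchy--Schwarz inequality. Also $G(0)=1$ and $G'(0)=-I(X:C|B)$.

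So $u=1-\mathrm{Re}\,G$ is a bounded nonnegative harmonic function in the strip. For $0<x<1/2$ the Poisson formula gives
\[
u(x)\ge\int\frac{\sin2\pi x}{\cosh2\pi t+\cos2\pi x}\,u(\tfrac12+it)\,dt .
\]
Dividing by $x$ and letting $x\to0$, we obtain
\[
I(X:C|B)\ge\int\frac{\pi}{\cosh^2\pi t}\,u(\tfrac12+it)\,dt .
\]
By Bernstein's inequality, $u(\frac12+it)$ is $\Omega$-Lipschitz in $t$. Put $u_0=u(\frac12)\le2$. Then $u(\frac12+it)\ge u_0/2$ for $|t|\le u_0/(2\Omega)$, and this interval lies in $[-\frac12,\frac12]$. Hence $u_0^2\le5\,\Omega\,I(X:C|B)$. It remains to note that $\|\sqrt\rho-\Theta\sqrt{\rho_{BC}}\|_2^2=2u_0$.
\end{proof}

For a finite partially ordered set $h$, let $\mathcal P_h=\{t\in[0,T]^h:\ t_i\le t_j\text{ for }i<j\}$ be its order polytope. We measure a facet $\{t_i=t_j\}$ by the volume of its projection along $t_j$.

\begin{lemma}\label{polytope}
Let $n_-(i)$ be the number of points $\le i$, and let $n_+(j)$ be the number of points $\ge j$. If $j$ covers $i$, the facet $\{t_i=t_j\}$ has measure at most $T^{-1}\big(n_-(i)+n_+(j)\big)\vol\mathcal P_h$. If $j$ is minimal, the facet $\{t_j=0\}$ has measure at most $T^{-1}n_+(j)\vol\mathcal P_h$.
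\end{lemma}

\begin{proof}
The vector fields $\sum_{k\le i}t_k\,\p/\p t_k$ and $\sum_{k\ge j}(t_k-T)\,\p/\p t_k$ have divergences $n_-(i)$ and $n_+(j)$. The first index set is closed downwards and the second is closed upwards, so both fields have nonnegative outward flux through every facet. On $\{t_i=t_j\}$ their flux densities are $t_i$ and $T-t_j$, which add up to $T$. On $\{t_j=0\}$ the second has flux density $T$. Both bounds follow from the divergence theorem.
\end{proof}

\section{Test manifolds generate the torsion}

Let $\mathfrak N$ be the unoriented bordism ring. We use two classical results.

By Thom \cite{Thom}, classes in $\mathfrak N$ are determined by their Stiefel--Whitney numbers, and $\mathfrak N$ is a polynomial ring over $\ZZ_2$ with one generator in each dimension $n\ne2^a-1$. An $n$-manifold can serve as a generator if and only if $s_n=1$, where $s_n$ is the sum of the $n$th powers of the Stiefel--Whitney roots. In particular, the even-dimensional real projective spaces are generators.

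By Wall \cite{Wall}, the classes of manifolds whose $w_1$ is pulled back from a circle form a subring $\mathfrak W\subset\mathfrak N$. It is a polynomial ring with generators in the dimensions $2k-1$ and $2k$, for $k$ not a power of two, and $2^{a+1}$, for $a\ge1$. Taking the submanifold dual to $w_1$ is a derivation $\p$ of $\mathfrak W$. The subring $\mathfrak W$ contains all squares, and $\p$ annihilates them. The torsion of $\Omega^{SO}_*$ maps isomorphically onto $\p\mathfrak W$.

\begin{lemma}\label{generators}
Every element of $\p\mathfrak W$ is a sum of classes of test manifolds.
\end{lemma}

\begin{proof}
Call a manifold \emph{diagonal} if it is the quotient of a product of spheres, possibly empty, by a group of sign changes acting freely. Products of diagonal manifolds are diagonal. So is the projectivization, over a diagonal manifold, of a sum of at least two line bundles associated with characters of the group. A diagonal manifold is orientable if and only if all elements of the group are even. It has the form (\ref{test}) if it is orientable and its first sphere is an $S^2$ on which the group acts with image $\{\pm1\}$.

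Let $k$ not be a power of two. By Lucas's theorem there is an even $j$ with $2\le j\le2k-4$ such that $\binom{2k-2}{j}$ is even.

If $j=2$, put $E=\RP^2$. Otherwise let $E$ be the projectivization of $\lambda\oplus\RR^{j-2}$ over $\RP^2$, where $\lambda$ is the tautological line bundle. In both cases $l=w_1(E)$ satisfies $l^j\ne0$. To see this in the second case, let $a=w_1(\lambda)$ and let $x$ be the tautological class of the projectivization. Then $l=a+a+(j-1)x=x$ and $x^{j-1}=ax^{j-2}$, so $x^j=a^2x^{j-2}\ne0$.

Put $r=2k-j$, and let $Y_k$ be the projectivization of $\det TE\oplus\RR^{r-1}$ over $E$, with tautological class $y$. It has dimension $2k-1$. Its vertical Stiefel--Whitney roots are $y+l,y,\dots,y$, and $(y+l)y^{r-1}=0$. Since $r$ is even, $Y_k$ is orientable. Integration over the fiber takes $y^{2k-1}$ to $l^j$, and takes $(y+l)^{2k-1}$ to $\binom{j+r-2}{j}l^j$. Therefore
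\[
s_{2k-1}[Y_k]=\binom{2k-2}{j}+(r-1)=1 .
\]

Let $\tau$ be the involution of $Y_k$ which reverses one of the trivial summands in $\det TE\oplus\RR^{r-1}$. It reverses the orientation. So its mapping torus $X_k$ lies in $\mathfrak W$, and $\p X_k=Y_k$. Since $\Sq^1s_{2k-1}=s_{2k}$, the Wu formula gives
\[
s_{2k}[X_k]=(w_1s_{2k-1})[X_k]=s_{2k-1}[Y_k]=1 .
\]

By Thom's theorem, the classes $X_k$, $Y_k$ and $(\RP^{2^a})^2$ are algebraically independent. They lie in $\mathfrak W$ and have the dimensions of its generators, so they generate it. A monomial in them that contains no $X_k$ is annihilated by $\p$. Hence $\p\mathfrak W$ is spanned by the classes
\[
\p(X_kA)=Y_kA+X_k\,\p A,\qquad A\in\mathfrak W .
\]

The $Y_k$ and the even-dimensional projective spaces generate $\mathfrak N$. So $A$ is represented by a disjoint union of diagonal manifolds. Let $\tilde A$ be its orientation double cover, and consider $(Y_k\times\tilde A)/\ZZ_2$, where $\ZZ_2$ acts on $Y_k$ by $\tau$. Each component of this manifold is diagonal and orientable. Its group acts on the first sphere of $Y_k$ with image $\{\pm1\}$. So each component is a test manifold.

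The class of this manifold depends only on the bordism class of the double cover $\tilde A\to A$, and the dependence is $\mathfrak N$-linear. The bordism class of the cover is determined by the Stiefel--Whitney numbers of $A$. We may therefore compute it using a representative whose $w_1$ is pulled back from a circle. Now $\mathfrak N_*(S^1)$ is the free $\mathfrak N$-module on a point and the identity map of the circle, and the coefficients of our class in this basis are $A$ and $\p A$. These two basis elements give $Y_k$ and $X_k$, respectively. Hence $(Y_k\times\tilde A)/\ZZ_2$ represents $Y_kA+X_k\,\p A$.
\end{proof}

\end{document}
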